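\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{example}{Example}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\G}{\mathbb G}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\sq}{\square}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The Onsager--Yang law on circle patterns}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Ising model, circle patterns, critical exponents, Poisson--Delaunay triangulation}

\begin{document}

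\begin{abstract}
We determine the critical behaviour of the Ising model on circle patterns with the
coupling constants of Lis. Without periodicity or a bounded angle assumption, we prove that at
and just below the critical temperature the spin correlations agree with those of the
square lattice, up to one factor per spin and a power-law error. In particular, the
magnetization obeys the Onsager--Yang law with exponent $1/8$. The results apply to the
Poisson--Delaunay triangulation.
\end{abstract}

\maketitle

\section{Introduction}

The magnetization of the Ising model on the square lattice vanishes like
$(\beta-\beta_c)^{1/8}$ at the critical point. This law, announced by Onsager and derived
by Yang~\cite{Yang}, was followed by the computation of the decay $r^{-1/4}$ of the
critical two-point function~\cite{Wu}, and of the Painlev\'e scaling function that
interpolates between the two regimes~\cite{WMTB}. Universality predicts the same
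asymptotics on a wide range of planar graphs, with only the temperature scale and one
amplitude per spin depending on the graph.

The main results confirming this prediction rest on integrability or on periodicity.
Chelkak, Izyurov and Mahfouf~\cite{CIM} treated isoradial graphs with bounded angles,
along the Z-invariant family of Baxter~\cite{Baxter}. Mahfouf~\cite{Mah1,Mah2} proved
universality of spin correlations and of near-critical exponents on doubly periodic
graphs. For random lattices such as the Poisson--Delaunay triangulation the evidence is
numerical~\cite{JKV}.

Lis~\cite{Lis} found critical Ising models that need have neither structure. They are
associated with circle patterns, that is, tilings of the plane by cyclic polygons. Under
uniform geometric bounds he proved exponential decay for $\beta<1$, infinite
susceptibility at $\beta=1$ and a linear lower bound on the magnetization for $\beta>1$,
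and he asked about universality. His models are special s-embeddings, for which there is
now a rich theory of crossing estimates and scaling
limits~\cite{Chelkak,MahRSW,Park,Mah2,CW}. As explained in~\cite[Sect.~1.1]{CW}, under
uniform geometric bounds this theory leads to convergence of critical spin correlations
normalized by one-arm probabilities. Such statements leave the normalization itself
undetermined.

In this article we prove the prediction, including the normalization and a rate of
convergence, for spins placed at the vertices of a circle pattern. At criticality we only
ask that the sizes and the local numbers of faces grow more slowly than any power. Below
the critical temperature we also ask that the couplings grow equally slowly and that an
explicit weighted edge length have a density, which then fixes the temperature scale. The
Poisson--Delaunay triangulation qualifies, and to our knowledge this is the first proof of
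the Onsager--Yang law on such a random lattice. For the model of~\cite{Lis} itself, with
spins at the centres of the circles, we obtain the exponents $\eta=1/4$, $\nu=1$ and
$\gamma=7/4$ up to multiplicative constants.

We use neither crossing estimates nor the regularity theory of s-holomorphic functions.
The starting point is the fact, due to Lis~\cite{Lis14a,Lis}, that the critical Kac--Ward
transition operator is a contraction which fixes an explicit vector. We observe that it
also has a uniform spectral gap on every face. The Kac--Ward operator is therefore a Dirac
operator plus a coercive term, much like the lattice fermions of Wilson~\cite{Wilson}.
This gives convergence of resolvents in norm, even in the presence of branch points, and
hence convergence of high derivatives of log-correlations in the temperature. The view of
spin correlations as determinants of branched Dirac operators goes back to Sato, Miwa and
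Jimbo~\cite{SMJ} and Palmer~\cite{Palmer}; see~\cite{Dubedat} for a lattice version. As
in~\cite{CIM}, we identify the limit by comparison with an exactly solved lattice.

Our method works on one side of the critical point, namely the ordered phase of the
pattern, which is dual to the disordered phase of the graph of centres. We do not treat
the other side, except for isoradial graphs, where the two graphs play symmetric roles. We
also say nothing about constant couplings on the Poisson--Delaunay triangulation, the case
simulated in~\cite{JKV}.

The theorems are stated in Sect.~\ref{sec:main}. In Sect.~\ref{sec:KW} we compare the
Kac--Ward operator with the Dirac operator, and Sect.~\ref{sec:proof} contains the proofs
of the theorems. The Poisson--Delaunay triangulation is discussed in
Sect.~\ref{sec:random}. The facts that we need about the continuum operator are proved in
Appendix~\ref{app}.

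\section{Main results}\label{sec:main}

By a \emph{circle pattern} $\G^*=(V^*,E^*)$ we mean a locally finite edge-to-edge tiling
of $\C$ by convex polygons, each inscribed in a circle. Let $\G=(V,E)$ be the dual graph.
We write $P_v$ for the face dual to $v\in V$ and $e^*$ for the side dual to $e\in E$; this
side has length $|e^*|$ and midpoint $z_e$. For $e=\{v,u\}$, let
$\theta_{(v,u)}\in(0,\pi)$ be half the angle of the arc that $e^*$ cuts off from the
circle of $P_v$, on the side away from $P_v$. Thus $\sum_{u\sim v}\theta_{(v,u)}=\pi$. We
assume the Delaunay condition $\theta_{(v,u)}+\theta_{(u,v)}<\pi$, but a face need not
contain the centre of its circle. Following~\cite{Lis}, set
\begin{equation}\label{eq:cc}
x_e=\sqrt{\tan\tfrac{\theta_{(v,u)}}2\tan\tfrac{\theta_{(u,v)}}2}
=\tanh J_e=e^{-2J^*_e}.
\end{equation}
We denote by $\la\cdot\ra^*_\beta$ the infinite volume `+' state on $\G^*$ with couplings
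$\beta J^*$, and by $\la\cdot\ra^f_\beta$ the free state on $\G$ with couplings $\beta J$.
At $\beta=1$ the two models are Kramers--Wannier dual. We write
$\sigma_A=\prod_{a\in A}\sigma_a$. The superscript $\sq$ refers to the pattern $\Z^2$, for
which $x_e=\sqrt2-1$.

A function of $z\in\C$ is \emph{subpolynomial} if it is $O((1+|z|)^\varepsilon)$ for every
$\varepsilon>0$. A pattern is \emph{tame} if the number of edges meeting the disc
$B(z,1)$, and the diameters of the faces meeting it, are subpolynomial. A family of
positive numbers $(w_e)_{e\in E}$ has \emph{density} $\m>0$ if $w_e$ is subpolynomial in
$z_e$, and there is $\kappa\in(0,1]$ such that for every $\varepsilon>0$,
\begin{equation}\label{eq:density}
\Big|\sum_{z_e\in Q}w_e|e^*|-\m h^2\Big|\le C_\varepsilon h^{2-\kappa}(h+|z|)^\varepsilon
\end{equation}
for all squares $Q=z+[0,h)^2$ with $z\in\Z^2$ and $h\in\mathbb N$. On $\Z^2$ the family
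$(2J^*_e)$ has density $\m^\sq=2\log(1+\sqrt2)$.

Our main result is the following. From now on $\gamma$ denotes a positive exponent that
depends at most on $\kappa$ and may change from line to line.

\begin{theorem}\label{thm:yang}
Let $\G^*$ be a tame circle pattern on which $(2J^*_e)$ has density $\m$. There are
positive numbers $(C_a)_{a\in V^*}$ such that, as $\beta\downarrow1$,
\[
\la\sigma_a\ra^*_\beta=C_a\big(2\sqrt2\,\m\,(\beta-1)\big)^{1/8}
\big(1+O((\beta-1)^\gamma)\big),
\]
uniformly in $|a|\le(\beta-1)^{-3/2}$.
\end{theorem}

The same amplitudes govern the multipoint correlations. Fix an even $n$ and $c>0$. We call
$A\subset V^*$ \emph{$L$-spread} if it consists of $n$ points of $B(0,L)$ at mutual
distances at least $cL$. Let $A'$ be obtained by moving each point of $A$ to a nearest
point of~$\Z^2$.

\begin{theorem}\label{thm:multi}
Let $\G^*$ be a tame circle pattern. There are positive numbers $(C_a)_{a\in V^*}$ such
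that, uniformly over $L$-spread sets $A$ as $L\to\infty$, the relation
\begin{equation}\label{eq:univ}
\la\sigma_A\ra^*_\beta=\Big(\prod_{a\in A}C_a\Big)\la\sigma_{A'}\ra^\sq_{\beta'}
\big(1+O(L^{-\gamma})\big)
\end{equation}
holds
\begin{itemize}
\item[(i)] for $\beta=\beta'=1$;
\item[(ii)] uniformly for $1\le\beta\le1+K/L$ and $\m^\sq(\beta'-1)=\m(\beta-1)$, where $K$
is any constant, provided that $(2J^*_e)$ has density $\m$. In this case the $C_a$ are
those of Theorem~\ref{thm:yang}.
\end{itemize}
\end{theorem}

For $n=2$, part (i) gives
$\la\sigma_a\sigma_b\ra_1^*\sim C_aC_b\,2^{5/24}e^{3\zeta'(-1)}|a-b|^{-1/4}$
by~\cite{Wu,CIM}. Part (ii) shows that
$\la\sigma_a\sigma_b\ra^*_\beta/\la\sigma_a\ra^*_\beta\la\sigma_b\ra^*_\beta$ is
asymptotically the scaling function of~\cite{WMTB}, evaluated at $\m(\beta-1)|a-b|$.

A pattern has \emph{bounded geometry} if all angles $\theta$ lie in a compact subset of
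$(0,\pi/2)$ and all radii lie in a compact subset of $(0,\infty)$. These are the
hypotheses of~\cite{Lis}, and under them no density is needed. We identify $v\in V$ with
the centre of its circle, and $\asymp$ means equality up to constant factors.

\begin{theorem}\label{thm:lis}
Let $\G^*$ have bounded geometry. There are $c,C>0$ such that
\begin{itemize}
\item[(i)] for $1/2\le\beta\le1$ and distinct $u,v\in V$,
\[
c\,|u-v|^{-1/4}\,\mathbf 1_{\{(1-\beta)|u-v|\le c\}}\le\la\sigma_u\sigma_v\ra^f_\beta
\le C|u-v|^{-1/4}e^{-c(1-\beta)|u-v|};
\]
\item[(ii)] $\sum_{u\in V}\la\sigma_u\sigma_v\ra^f_\beta\asymp(1-\beta)^{-7/4}$ for
$1/2\le\beta<1$, uniformly in $v\in V$;
\item[(iii)] $\la\sigma_a\ra^*_\beta\asymp(\beta-1)^{1/8}$ for $1<\beta\le2$, uniformly in
$a\in V^*$.
\end{itemize}
\end{theorem}

We close this section with three examples.

\begin{example}
The Delaunay triangulation of a Poisson process of unit intensity is almost surely tame,
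with $\m=\pi/2$ (Proposition~\ref{prop:poisson}). Hence its critical point for the
couplings~\eqref{eq:cc} is $\beta=1$, and almost surely, for every vertex $a$,
\[
\la\sigma_a\ra^*_\beta\sim C_a\big(\sqrt2\,\pi(\beta-1)\big)^{1/8}.
\]
\end{example}

\begin{example}
If $\G^*$ is isoradial with bounded angles, then $\G$ is a circle pattern too, and
Theorem~\ref{thm:lis} describes both sides of the transition on each of the two graphs.
The couplings $\beta J$ are in general not Z-invariant for $\beta\ne1$, so this is not
contained in~\cite{CIM}.
\end{example}

\begin{example}
For the triangular lattice with unit sides, $\m=\sqrt3\log3$, and $C_a^8=\sqrt{2/3}$
by~\cite{CIM}. Theorem~\ref{thm:yang} gives
$(\la\sigma_a\ra_\beta^*)^8\sim4(\beta-1)\log 3$, in agreement with the classical exact
solution.
\end{example}

\section{The Kac--Ward operator and the Dirac operator}\label{sec:KW}

In this section we write the Kac--Ward operator in real coordinates and prove that its
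quadratic form controls the gradient (Lemmas~\ref{lem:wilson} and~\ref{lem:poincare}). We
then show that every lattice function is close to a continuum spinor with almost the same
Dirac derivative, and we identify the behaviour of this spinor at the branch points
(Proposition~\ref{prop:approx}).

Let $\cH$ be the space of finitely supported $f:E\to\C$, with the real scalar product
$\la f,g\ra=\sum_e|e^*|\Re(f(e)\overline{g(e)})$. Fix $v\in V$ and list the edges at $v$
counterclockwise as $e_1,\dots,e_N$. Let $\theta_j$ be the corresponding angles and
$n_{v,e_j}=e^{i\alpha_j}$ the outer normals of $P_v$, with
$\alpha_{j+1}-\alpha_j=\theta_j+\theta_{j+1}$. The \emph{outgoing} and \emph{incoming}
amplitudes $y(f),y'(f)\in\mathbb R^N$ of $f$ at $v$ are defined by
\begin{equation}\label{eq:amp}
y_j+iy'_j=|e_j^*|^{1/2}e^{i\alpha_j/2}f(e_j).
\end{equation}
The two normals at an edge are opposite, so an amplitude that is outgoing at one endpoint
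is, up to sign, incoming at the other. Hence the outgoing amplitudes at all vertices form
orthonormal coordinates on $\cH$, and so do the incoming ones. We define $\Lambda$ by
requiring at every vertex that
\[
y'(\Lambda f)=-Ky(f),\qquad K_{jl}=\sgn(l-j)\sqrt{t_jt_l},\qquad t_j=\tan\tfrac{\theta_j}2 .
\]
Draw the edges of $\G$ as curves that cross the dual sides at right angles. The turning
angle from the side $e_j^*$ to the side $e_l^*$ is then
$\alpha_l-\alpha_j-\pi\sgn(l-j)$. It follows that $\Lambda$ is the Kac--Ward transition
matrix of~\cite[Sect.~3]{Lis} with half-edge weights $\sqrt{t_j}$, written in the basis in
which the directed edge leaving $v$ along $e_j$ has coordinate $e^{-i\alpha_j/2}y_j$.

Let $A\subset V^*$ be a finite set, whose points we call \emph{vortices}. A \emph{cut} is
a set of sides in which exactly the vortices have odd degree; it includes an infinite path
if $|A|$ is odd. For each side $e^*$ of a cut, choose one adjacent face, and at this face
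replace $f(e)$ by $-f(e)$ in~\eqref{eq:amp}. This defines $\Lambda_A$, the transition
matrix with the signs of the weights reversed on the cut. Equivalently, $f$ is now a
\emph{spinor}, a two-valued function that changes sign around each vortex. Computations
within a single face are not affected.

Fix weights $(w_e)$ of density $1$, and let $M$ be multiplication by $w$. Every tame
pattern has such weights: one can take the \emph{area weights}
$w_e=\sum_{v\in e}\operatorname{area}(P_v)/\operatorname{perimeter}(P_v)$, for which
$\kappa=1$. On $\Z^2$ we take $w_e=1/2$. For $s\ge0$, consider the Ising model on $\G^*$
with domain wall weights
\begin{equation}\label{eq:linear}
x_e/(1+sw_e).
\end{equation}
Let $\Phi_A(s)$ be the logarithm of the expectation of $\sigma_A$ in its `+' state. For a
finite $D\subset V^*$ with connected complement, let $\Phi_{A,D}(s)$ be the same quantity
with the spins outside $D$ fixed to $+1$. Let $E_D$ consist of the edges whose dual has an
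endpoint in $D$, and let $\cH_D$ be the functions supported on $E_D$. Put $S=(1+sM)^{-1}$
and compress all operators to $\cH_D$. The Kac--Ward formula~\cite{KW,KLM} states that the
determinant of $T_A=1-S^{1/2}\Lambda_AS^{1/2}$ is the square of the generating function of
even subgraphs of $E_D$ with the corresponding signed weights. These subgraphs are the
domain walls, so
\begin{equation}\label{eq:det}
\Phi_{A,D}(s)=\frac12\log\frac{\det T_A}{\det T_\emptyset}
=\frac12\log\frac{\det(1-\Lambda_A+sM)}{\det(1-\Lambda_\emptyset+sM)}.
\end{equation}

For the rest of the section we fix $f\in\cH$ and write
\[
g=f-\Lambda_Af,\qquad W=W(f)=\la g,f\ra .
\]
Let $\|f\|_v$ be the norm of the restriction of $f$ to the edges at $v$. Part (c) below
refines~\cite[Sect.~5]{Lis}, and is a form of Smirnov's idea of integrating the square of
a fermion~\cite{Smirnov}.

\begin{lemma}\label{lem:wilson}
We have $\|\Lambda_A\|\le1$, and there are numbers $F_v\in\C$, each depending linearly on
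the values of $f$ at the edges at $v$, such that the following hold with absolute
constants.
\begin{itemize}
\item[(a)] $\|g\|^2+\sum_v\sum_{e\ni v}|e^*||f(e)-F_v|^2\le CW$.
\item[(b)] For all complex numbers $\varphi_e$, $\varphi_v$, with $v$ ranging over the
endpoints of edges in the support of $f$,
\[
\Big|\la g,\varphi\ra-\Re\sum_vF_v\sum_{e\ni v}|e^*|n_{v,e}\varphi_e\Big|^2
\le CW\sum_v\sum_{e\ni v}|e^*||\varphi_e-\varphi_v|^2 .
\]
\item[(c)] $b_v:=\sum_{e\ni v}|e^*|n_{v,e}f(e)^2=\Gamma_v+O(\|f\|_v\|g\|_v)$, where
$\Gamma_v\ge0$ and $\sum_v\Gamma_v=2W$.
\end{itemize}
\end{lemma}

\begin{proof}
The top eigenvalue of the real antisymmetric matrix $K$ was found in~\cite{Lis14a}, and we
also need the next one. For $y\in\C^N$ put
$\Sigma_j=\sum_{l>j}\sqrt{t_l}y_l-\sum_{l\le j}\sqrt{t_l}y_l$. Then $\Sigma_N=-\Sigma_0$
and $2\sqrt{t_j}y_j=\Sigma_{j-1}-\Sigma_j$. For $\nu>0$, the equation $Ky=i\nu y$ becomes
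$\Sigma_j=e^{2i\arctan(t_j/\nu)}\Sigma_{j-1}$. So $i\nu$ is an eigenvalue, necessarily
simple, if and only if
\[
\textstyle\sum_j\arctan(t_j/\nu)\in\frac\pi2+\pi\Z .
\]
The sum is decreasing in $\nu$ and equals $\pi/2$ at $\nu=1$. It is at most $3\pi/2$ at
$\nu=1/3$, because $\arctan3t\le3\arctan t$. Thus all eigenvalues other than $\pm i$ have
modulus at most $1/3$. Since $|e_j^*|$ is proportional to $\sin\theta_j$, the recursion
shows that the eigenvector for $\nu=1$ is $(|e_j^*|^{1/2}e^{i\alpha_j/2})_j$. Consequently
$-Ky(c)=y'(c)$ for every constant $c\in\C$, the vectors $y(c)$ fill a $K$-invariant plane
$\Pi$ on which $K$ is an isometry, and $\|K\|\le1/3$ on $\Pi^\perp$.

Define $F_v$ by $y(f)=y(F_v)+p_v$ with $p_v\perp\Pi$. Then $y'(\Lambda_Af)=y'(F_v)+q_v$,
where $q_v\perp\Pi$ and $|q_v|\le|p_v|/3$. Therefore $\|\Lambda_A\|\le 1$ and
\[
2W=\|g\|^2+\|f\|^2-\|\Lambda_Af\|^2\ge\|g\|^2+\tfrac89\textstyle\sum_v|p_v|^2 .
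\]
As $y'(f)-y'(F_v)=y'(g)+q_v$, this proves (a). Next,
\[
\la g,\varphi\ra=\sum_v\big(y(F_v)\cdot y(\varphi)-y'(F_v)\cdot y'(\varphi)\big)
+\sum_v\big(p_v\cdot y(\varphi-\varphi_v)-q_v\cdot y'(\varphi-\varphi_v)\big).
\]
By~\eqref{eq:amp} the first sum is the main term in (b), and the Cauchy--Schwarz
inequality bounds the second. Finally, $b_v=|y|^2-|y'|^2+2i\,y\cdot y'$ with $y=y(f)$ and
$y'=y'(f)=y'(g)-Ky$. Since $y\cdot Ky=0$, we get
\[
b_v=\Gamma_v-2y'\cdot y'(g)+2i\,y\cdot y'(g),\qquad\Gamma_v=|y|^2-|Ky|^2+|y'(g)|^2,
\]
which is (c).
\end{proof}

We need some conventions about scales. The pattern is tame, $\rho$ is a large parameter,
and $f$ is supported in $B(0,\rho^{21})$. We write $X\lesssim Y$ if
$X\le C_\varepsilon\rho^\varepsilon Y$ for every $\varepsilon>0$. Let $d\ge2$ be the least
integer that bounds, within $B(0,2\rho^{21})$, the weights $w_e$, the diameters of faces,
and the number of edges meeting a unit disc. Then $d\lesssim1$. \emph{For bounded geometry
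and area weights, $d$ is bounded, and every $\lesssim$ in this section holds with a
constant independent of $\rho$.} Let $F$ be equal to $F_v$ on $P_v$. For $X\subset\C$, we
write $\|F\|_X$ for the norm in $L^2(X)$, and $\|f\|_X$ for the norm of the restriction to
edges with $z_e\in X$.

\begin{lemma}\label{lem:poincare}
Let $Q$ be a square of side $h\ge2d$, and let $3Q$ be the concentric square of side $3h$.
Let $W_Q$ be the contribution of the faces meeting $3Q$ to the double sum in
Lemma~\ref{lem:wilson}(a).
\begin{itemize}
\item[(i)] If $3Q$ contains no vortex and $F_Q$ is the mean of $F$ on $Q$, then
$\|f-F_Q\|_Q^2+\|F-F_Q\|_Q^2\lesssim h^2W_Q$.
\item[(ii)] The same holds for $|f|$ and $|F|$, wherever the vortices are.
\item[(iii)] If $3Q$ contains one vortex, and it lies in $Q$, then
$\|f\|_Q^2+\|F\|_Q^2\lesssim h^2W_Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $H(y)$ and $V(x)$ be the total variations of $F$ along the horizontal and vertical
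segments that cross $3Q$. Each segment meets $\lesssim h$ faces, and the segments meeting
$e^*$ form a set of measure at most $|e^*|$. By the Cauchy--Schwarz inequality,
$\int H^2+\int V^2\lesssim hW_Q$. Choose $x_0,y_0$ with $V(x_0)^2+H(y_0)^2\lesssim W_Q$ and
put $c=F(x_0+iy_0)$. Then
\[
|F(x+iy)-c|\le\min\{H(y)+V(x_0),\,V(x)+H(y_0)\},
\]
so $\|F-c\|_Q^2\lesssim h^2W_Q$. The perimeter of $P_v$ is at most twice the sum of the
lengths of its two coordinate projections. Integrating the squares of the two bounds over
these projections, and summing over $P_v\subset3Q$, we obtain
$\sum_v\operatorname{perimeter}(P_v)|F_v-c|^2\lesssim h^2W_Q$. This gives
$\|f-c\|_Q^2\lesssim h^2W_Q$. As $|c-F_Q|^2\lesssim W_Q$ and the edges in $Q$ have total
length $\lesssim h^2$, part (i) follows. The proof of (ii) is the same. For (iii), choose
four such segments that form a rectangle around $Q$, and take $x_0+iy_0$ to be a corner.
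Since $F$ changes sign around the rectangle, $|c|^2\lesssim W_Q$, and we conclude as in
(ii).
\end{proof}

Apply (ii) on a grid of squares, first with $h=2d$, and then with an $h\lesssim1$ so large
that $\sum_{z_e\in Q}w_e|e^*|\ge h^2/2$ for all of them. This gives
\begin{equation}\label{eq:coercive}
\|F\|\lesssim\|f\|,\qquad\|f\|_{B(z,r)}\lesssim\|F\|_{B(z,r+4d)}+W^{1/2},\qquad
\|f\|^2\lesssim W+\|M^{1/2}f\|^2 .
\end{equation}

We turn to the continuum. For a finite $A\subset\C$, consider square integrable spinors on
$\C\setminus A$ with the scalar product $\Re\int\psi\overline{\varphi}$, and the
real-linear Dirac operator
\[
\cD\psi=-2\partial\overline\psi ,
\]
understood in the sense of distributions on $\C\setminus A$. For smooth $\varphi$ with
compact support in $\C\setminus A$ we have $\|\cD\varphi\|=\|\nabla\varphi\|$, and $\cD$ is
antisymmetric on such spinors. Wirtinger's inequality for antiperiodic functions gives
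Hardy's inequality
\begin{equation}\label{eq:hardy}
\big\||z-a|^{-1}\varphi\big\|_{B(a,r)}\le2\|\nabla\varphi\|
\qquad\text{if }A\cap B(a,r)=\{a\}.
\end{equation}
The following facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:dirac}
Suppose that the points of $A$ are at mutual distances at least $10\lambda$, and that
$\psi,\cD\psi\in L^2$. Near each $a\in A$, the spinor $\psi$ is the sum of
$c_a(\psi)(z-a)^{-1/2}$ and an $H^1$ spinor, for a unique $c_a(\psi)\in\C$. Moreover, with
constants depending only on $|A|$:
\begin{itemize}
\item[(i)] for $r\le\lambda$,
$\|\psi-c_a(\psi)(z-a)^{-1/2}\|_{B(a,r)}\le Cr\big(\|\cD\psi\|+\lambda^{-1/2}\sum_b|c_b(\psi)|\big)$;
\item[(ii)] $\la\cD\psi,\psi'\ra+\la\psi,\cD\psi'\ra=2\pi\sum_a\Re(c_a(\psi)c_a(\psi'))$ for
any two such spinors;
\item[(iii)] let $\cD_A$ be the restriction of $\cD$ to spinors with all $c_a$ real. For
$s>0$ the operator $\mathcal R_A=s(\cD_A+s)^{-1}$ is a contraction of $L^2$. If $\Omega$
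lies in a disc of radius $\rho\ge1/s$ and $p\ge5$, then the Schatten norm satisfies
$\|\mathbf 1_\Omega\mathcal R_A\|_p^p\le C(s\rho)^2$.
\end{itemize}
\end{lemma}

We can now state the main result of this section. Let $A\subset\C$ be as in
Lemma~\ref{lem:dirac}, where $\lambda$ is at least a fixed positive power of $\rho$. For
bounded geometry it suffices that $\lambda$ be a large constant. We place one lattice
vortex within distance $1$ of each point of $A$, and no others. Lattice and continuum
spinors can then be identified outside the discs $B(a,d)$. Inside these discs only $|F|$
matters, and we choose signs arbitrarily. Take an integer $h$ with
$2d\le h\le\lambda^{1/4}$, and divide the plane into the squares of the grid $h\Z^2$. Call
a square $Q$ \emph{good} if $5Q\cap A=\emptyset$. Define
\[
G=h^{-2}\sum_{z_e\in Q}|e^*|g(e)\quad\text{on each good square }Q,
\]
and $G=0$ elsewhere. Note that $\|G\|\lesssim\|g\|$.

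\begin{proposition}\label{prop:approx}
There is $\psi\in L^2$ such that $\cD\psi=G$ and $\|F-\psi\|\lesssim W^{1/2}+h\|g\|$. With
$Y=W^{1/2}+\lambda^{1/2}\|g\|$ and $c_a=c_a(\psi)$, we have for all $a\in A$ and
$r\le\lambda$,
\[
|c_a|\lesssim Y,\qquad|\Im c_a|\lesssim\lambda^{-1/8}Y,\qquad
\|F-c_a(z-a)^{-1/2}\|_{B(a,r)}\lesssim(1+r\lambda^{-1/2})Y .
\]
\end{proposition}

\begin{proof}
We first show that for smooth spinors $\varphi$ with compact support in $\C\setminus A$,
\begin{equation}\label{eq:weak}
|\la F,\cD\varphi\ra+\la G,\varphi\ra|\lesssim(W^{1/2}+h\|g\|)\|\nabla\varphi\| .
\end{equation}
By~\eqref{eq:hardy}, multiplying $\varphi$ by a cutoff at scale $d$ increases
$\|\nabla\varphi\|$ at most by a constant factor. If $\varphi$ is supported in the discs
$B(a,20d)$, then~\eqref{eq:weak} follows from Lemma~\ref{lem:poincare}(iii)
and~\eqref{eq:hardy}. We may thus assume that $\varphi$ vanishes on the discs $B(a,10d)$.
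Let $\varphi_e$ be its mean on $e^*$, and $\varphi_v$ its mean on a disc of radius $d$
containing $P_v$. By the trace and Poincar\'e inequalities in these discs, the double sum
on the right of Lemma~\ref{lem:wilson}(b) is $\lesssim\|\nabla\varphi\|^2$. By Stokes'
theorem, $\sum_{e\ni v}|e^*|n_{v,e}\varphi_e=2\int_{P_v}\bar\partial\varphi$. Hence
\[
|\la g,(\varphi_e)\ra+\la F,\cD\varphi\ra|\lesssim W^{1/2}\|\nabla\varphi\| .
\]
The trace inequality, together with the Poincar\'e inequality in $3Q$ for good squares
and~\eqref{eq:hardy} for the others, gives
$|\la g,(\varphi_e)\ra-\la G,\varphi\ra|\lesssim h\|g\|\|\nabla\varphi\|$. This
proves~\eqref{eq:weak}. Since $\|\nabla\varphi\|=\|\cD\varphi\|$, the Riesz theorem
provides $F_1$ with $\|F_1\|\lesssim W^{1/2}+h\|g\|$ and
$\la F,\cD\varphi\ra+\la G,\varphi\ra=\la F_1,\cD\varphi\ra$. We take $\psi=F-F_1$.

Put $Y'=Y+\sum_a|c_a|$. By Lemma~\ref{lem:dirac}(i), the last inequality of the
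proposition holds with $Y'$ in place of $Y$. Fix $a$ and let $\ell=\lambda^{1/2}$. Then
\begin{equation}\label{eq:near}
\|F-c_a(z-a)^{-1/2}\|_{B(a,3\ell)}\lesssim Y',\qquad
\|f\|_{B(a,2\ell+d)}\lesssim\ell^{1/2}Y',
\end{equation}
where we used~\eqref{eq:coercive}. Let $0\le\chi\le1$ be smooth, equal to $1$ on
$B(a,\ell)$ and to $0$ outside $B(a,2\ell)$, with $|\nabla\chi|\le2/\ell$. Let $\chi_v$ be
its value at some point of $P_v$ and $\chi_e$ its mean on $e^*$. As $f(e)^2$ is
single-valued and the two normals at $e$ are opposite,
\[
\sum_v\chi_vb_v=\sum_v\sum_{e\ni v}|e^*|n_{v,e}(\chi_v-\chi_e)f(e)^2 .
\]
Replace $f(e)$ by $F_v$ on the right. Since $|\chi_v-\chi_e|\lesssim1/\ell$, the error is
$\lesssim\ell^{-1/2}Y'^2$ by Lemma~\ref{lem:wilson}(a) and~\eqref{eq:near}. By Stokes'
theorem the resulting sum is $-2\int F^2\bar\partial\chi$. By~\eqref{eq:near} again, up to
an error of the same order this equals
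\[
-2c_a^2\int\frac{\bar\partial\chi}{z-a}=2\pi c_a^2 .
\]
On the other hand, by Lemma~\ref{lem:wilson}(c), $\sum_v\chi_vb_v$ lies within distance
$\lesssim\ell^{1/2}Y'\|g\|\le\lambda^{-1/4}Y'^2$ of the interval $[0,2W]$. So $c_a^2$ lies
within distance $\lesssim\lambda^{-1/4}Y'^2$ of $[0,W/\pi]$. As $\lambda$ is large, this
implies $Y'\lesssim Y$. It remains to note that $(\Im c)^2\le|c^2-x|$ for all $c\in\C$ and
$x\ge0$.
\end{proof}

\section{Proofs of main results}\label{sec:proof}

In this section we first study the family~\eqref{eq:linear}. We localize the
determinants~\eqref{eq:det} (Lemma~\ref{lem:local}) and show that a high derivative of
$\Phi_A$ is almost independent of the pattern (Proposition~\ref{prop:trace}). A separate
estimate handles very small $s$ (Lemma~\ref{lem:far}). Integrating in $s$ then gives
universality for this family (Proposition~\ref{prop:linear}), and the Griffiths
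inequalities transfer it to the temperature variable.

We will use two facts about the square lattice. The Onsager--Yang formula, which holds for
the `+' state by~\cite{BGJS}, says that the magnetization at a supercritical coupling $J$
is $(1-\sinh^{-4}2J)^{1/8}$. In our parametrization this reads
\begin{equation}\label{eq:onsager}
\Phi^\sq_{\{0\}}(s)=\tfrac18\log(2\sqrt2\,s)+O(s).
\end{equation}
The second fact, needed only for Theorem~\ref{thm:lis}, is that for $0\le s\le1$ and
$z\ne0$,
\begin{equation}\label{eq:square}
\exp\Phi^\sq_{\{0,z\}}(s)\asymp\max(s,1/|z|)^{1/4}.
\end{equation}
It follows from~\eqref{eq:onsager}, the convergence of $|z|^{1/4}$ times the two-point
function for $s=0$ and for $s=1/|z|$ (\cite{Wu,WMTB} or~\cite[Theorem~1.1]{CIM}), and
monotonicity in $s$ and in $z$~\cite{MMS}.

Set $\eta=\kappa/10^4$. A \emph{window} of radius $\rho$ around $z_0$, where
$|z_0|\le\rho^{20}$, is a set $D\subset V^*\cap B(z_0,2\rho)$ that contains
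$V^*\cap B(z_0,\rho)$ and has connected complement. For large $\rho$ one obtains a window
by filling the holes of $V^*\cap B(z_0,\rho)$. A quantity is \emph{negligible} if it
decays faster than every power of $\rho$. On $\cH_D$, define
\[
R_A=(1-\Lambda_A+sM)^{-1},\qquad B_A=sM^{1/2}R_AM^{1/2}.
\]
If $\|\xi\|=1$ and $f$ is either $sR_AM^{1/2}\xi$ or $sR_A^*M^{1/2}\xi$, then
$W(f)+s\|M^{1/2}f\|^2=s\la\xi,M^{1/2}f\ra$. With~\eqref{eq:coercive} this gives, for
$0<s\le1$,
\begin{equation}\label{eq:apriori}
\|M^{1/2}f\|\le1,\qquad W(f)\le s,\qquad\|f\|\lesssim1 .
\end{equation}
In particular $\|B_A\|\le1$.

\begin{lemma}\label{lem:local}
Let $D$ be a window of radius $\rho$ around $z_0$. Let $A\subset V^*\cap B(z_0,\rho/10)$
and $\rho^{-1/(1+\eta)}\le s\le1$. Then
\begin{itemize}
\item[(i)] $|\Phi_{A,D}(s)|\lesssim\rho^2/s$, and $\Phi_{A,D}(s)-\Phi_A(s)$ is negligible;
\item[(ii)] if the mutual distances in $A$ are at least $c\rho$, then
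$\Phi_A(s)-\sum_{a\in A}\Phi_{\{a\}}(s)$ is negligible;
\item[(iii)] up to a negligible operator, the entries of $R_A$ are sums over walks of
diameter $o(\rho)$, whose weights depend on $A$ only through the sign collected on the cut.
\end{itemize}
\end{lemma}

\begin{proof}
For $f\in\cH_D$ and $\hat f=S^{1/2}f$ we have
$\la T_Af,f\ra=W(\hat f)+s\|M^{1/2}\hat f\|^2$ and
$\|f\|^2=\|\hat f\|^2+s\|M^{1/2}\hat f\|^2$. So $\la T_Af,f\ra\gtrsim s\|f\|^2$
by~\eqref{eq:coercive}. Since $1-T_A$ is a contraction, $\|T_Af\|^2\le2\la T_Af,f\ra$.
Hence $U_A=1-T_A/2$ satisfies $\|U_Af\|^2\le\|f\|^2-\frac12\la T_Af,f\ra$, and so
$1-\|U_A\|\gtrsim s$. Therefore
\[
R_A=\tfrac12S^{1/2}\sum_{j\ge0}U_A^j\,S^{1/2},\qquad
\Phi_{A,D}=-\tfrac12\sum_{j\ge1}\tfrac1j\Tr(U_A^j-U_\emptyset^j).
\]
As $\dim\cH_D\lesssim\rho^2$, this gives the bound in (i), and the terms with
$j\ge\rho^{1-\eta/3}$ are negligible in both series. One step of $U_A$ moves an edge by at
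most $d$, which proves (iii).

The remaining traces are sums over closed walks of diameter $o(\rho)$. Such a walk
contributes to $\Tr(U_A^j-U_\emptyset^j)$ only if it winds around a vortex, and then it
stays in $B(z_0,\rho/2)$. So doubling the radius of the window changes $\Phi_{A,D}$
negligibly, and summing over the radii $2^i\rho$ completes (i). In the situation of (ii),
each walk winds around at most one vortex, so the contributions are additive.
\end{proof}

\begin{proposition}\label{prop:trace}
There is an integer $k$, depending only on $\kappa$, with the following property. Let
$s_*$ be small and $\rho=s_*^{-1-2\eta}$. Let $D$ and $D'$ be windows of radius $\rho$
around $z_0$ in $\G^*$ and in $\Z^2$. Let $A\subset V^*\cap B(z_0,\rho/20)$ have at most
$n$ points, at mutual distances at least $s_*^{-1/30}$. Then for $s\in[s_*,4^ks_*]$,
\[
s^k\big|\partial_s^k(\Phi_{A,D}-\Phi^\sq_{A',D'})\big|\le Cs^\gamma,\qquad
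s^k\big|\partial_s^k\Phi^\sq_{A',D'}\big|\le Cs^{-4\eta}.
\]
\end{proposition}

\begin{proof}
Let $\lambda=s_*^{-1/40}$, $h=\lfloor\lambda^{1/4}\rfloor$ and $\delta=\lambda^{-\kappa/8}$.
Put $p=\lceil10^3/\kappa\rceil$ and $k=2p+1$. Let $\Omega$ be the union of the squares of
the grid $h\Z^2$ contained in $B(z_0,\rho/2)$, and let $\chi$ be the restriction to edges
with $z_e\in\Omega$. By~\eqref{eq:det},
\begin{equation}\label{eq:derivative}
s^k\partial_s^k\Phi_{A,D}=\tfrac12(-1)^{k-1}(k-1)!\,\Tr(B_A^k-B_\emptyset^k).
\end{equation}
By Lemma~\ref{lem:local}(iii), up to a negligible error only closed walks of diameter
$o(\rho)$ that wind around a vortex contribute to this trace. They stay in $\Omega$, so we
may replace each $B$ by $\chi B\chi$.

Let $X$ be the space of continuum spinors that are constant on each good square of
$\Omega$ and vanish elsewhere. Let $P$ be the orthogonal projection onto $X$, and let
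$\mathcal B_A=P\mathcal R_AP$. The operator $\mathcal B_A$ does not depend on the pattern.
By~\eqref{eq:density}, the masses $\mu_Q=\sum_{z_e\in Q}w_e|e^*|$ satisfy
$|\mu_Q/h^2-1|\lesssim h^{-\kappa}$. Define an isometry $\iota:X\to\cH_D$ by
$(\iota\xi)(e)=h(w_e/\mu_Q)^{1/2}\xi_Q$ for $z_e\in Q$. We claim that
\begin{equation}\label{eq:norm}
\|\chi B_A\chi-\iota\mathcal B_A\iota^*\|\lesssim\delta .
\end{equation}

For either choice of $f$ in~\eqref{eq:apriori}, Lemma~\ref{lem:poincare} shows that $f$ and
$F$ are, up to an error $\lesssim hs^{1/2}\le\delta$ in norm, equal to $F_Q$ on good
squares and to zero on the others. Hence
\begin{equation}\label{eq:coarse}
\|(\chi-\iota\iota^*)B_A\|+\|(\chi-\iota\iota^*)B_A^*\|\lesssim\delta,\qquad
\|\iota^*M^{1/2}f-PF\|\lesssim\delta .
\end{equation}
Now take $\xi\in X$ of norm one and $f=sR_AM^{1/2}\iota\xi$. On $E_D$ we have
$g=s(M^{1/2}\iota\xi-Mf)$, and off $E_D$ the function $g$ is negligible by
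Lemma~\ref{lem:local}(iii). So $\|g\|\lesssim s$. Averaging over squares, with the same
approximation of $f$ and the estimate for $\mu_Q$, we find
$\|G-s(\xi-F)\|\lesssim s\delta$.

Apply Proposition~\ref{prop:approx}, in which $Y\lesssim s^{1/2}$. We obtain $\psi$ with
\[
\|F-\psi\|\lesssim s^{1/2},\qquad\|(\cD+s)\psi-s\xi\|\lesssim s\delta,\qquad
|\Im c_a(\psi)|\lesssim s^{1/2}\delta .
\]
Let $\varphi=\psi-\mathcal R_A\xi$. Since $c_a(\mathcal R_A\xi)$ is real,
$-\Re(c_a(\varphi)^2)\le(\Im c_a(\psi))^2$. By Lemma~\ref{lem:dirac}(ii),
\[
s\|\varphi\|^2=\la(\cD+s)\varphi,\varphi\ra-\pi\sum_a\Re(c_a(\varphi)^2)
\lesssim s\delta\|\varphi\|+s\delta^2 .
\]
Thus $\|F-\mathcal R_A\xi\|\lesssim\delta$. With~\eqref{eq:coarse} this
proves~\eqref{eq:norm}.

Both operators in~\eqref{eq:norm} are contractions of rank $\lesssim\rho^2$, and
$\delta\rho^{2/p}$ is a positive power of $s_*$. By Lemma~\ref{lem:dirac}(iii), the $p$-th
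powers of both Schatten $p$-norms are therefore at most $C(s\rho)^2\le Cs^{-4\eta}$. Write
the difference of the $k$-th powers of the two operators as a telescoping sum. Each term
contains their difference and at least $p$ consecutive copies of one of them. So
\[
|\Tr(\chi B_A\chi)^k-\Tr\mathcal B_A^k|\lesssim\delta s^{-4\eta}\le Cs^{\kappa/380},\qquad
|\Tr\mathcal B_A^k|\le Cs^{-4\eta}.
\]
The same argument applies to the empty set of vortices. It also applies to $\Z^2$ with
vortices $A'$, and gives the same operator $\mathcal B_A$, because
Proposition~\ref{prop:approx} allows the lattice vortices to be displaced by $1$. The
result follows from~\eqref{eq:derivative}.
\end{proof}

\begin{lemma}\label{lem:far}
If $A$ is $L$-spread, $L$ is large and $s\le L^{-20}$, then
$0\le\Phi_A(s)-\Phi_A(0)\le Cs^{1/30}$.
\end{lemma}

\begin{proof}
Take a window of radius $\rho=s^{-1-2\eta}$ around $0$, and let the parameter vary in
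$[s/2,s]$. As $n$ is even, we can choose the cut inside $B(0,2L)$. Let $\chi$ be the
restriction to edges in $B(0,3L)$; it has rank $\lesssim L^2$. We have
$R_A-R_\emptyset=R_A\chi(\Lambda_A-\Lambda_\emptyset)\chi R_\emptyset$, so
by~\eqref{eq:det},
\[
|\partial_s\Phi_{A,D}|\lesssim L^2\,\|\chi R_A^*M^{1/2}\|\,\|\chi R_\emptyset M^{1/2}\| .
\]
Inside $B(0,20L)$ we may use Lemma~\ref{lem:poincare} and~\eqref{eq:coercive} with the
value of $d$ for that disc, which is $o(L)$. Apply Lemma~\ref{lem:poincare}(ii) to a
square of side $8L$, and Lemma~\ref{lem:poincare}(iii) to a square of side $cL/10$ around
a vortex. This gives $\|\chi f\|^2\lesssim L^2W(f)$ for all spinors $f$.
By~\eqref{eq:apriori}, the first norm is $\lesssim Ls^{-1/2}$.

For the second norm, let $f=R_\emptyset M^{1/2}\xi$ with $\|\xi\|=1$. By
Lemma~\ref{lem:local}(iii) we may assume that $\xi$ is supported in $B(0,\rho/2)$, and then
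$\|f\|\lesssim1/s$ and $\|g\|\lesssim1$. Apply Proposition~\ref{prop:approx} with no
vortices and $h=2d$. Then $\psi\in H^1$ and $\la G,\psi\ra=\la\cD\psi,\psi\ra=0$. By
Lemma~\ref{lem:poincare}(i),
\[
W\le|\la g,f\ra-\la G,F\ra|+|\la G,F-\psi\ra|\lesssim W^{1/2}+1 .
\]
So $W\lesssim1$ and $\|F-\psi\|\lesssim1$. By the Gagliardo--Nirenberg inequality,
\[
\|\psi\|_{L^8}\le C\|\psi\|^{1/4}\|\nabla\psi\|^{3/4}\lesssim s^{-1/4}.
\]
H\"older's inequality and~\eqref{eq:coercive} now give $\|\chi f\|\lesssim Ls^{-1/4}$.

Altogether $|\partial_s\Phi_{A,D}|\lesssim L^4s^{-3/4}\le s^{-19/20}$, and by
Lemma~\ref{lem:local}(i), $\Phi_A(s)-\Phi_A(s/2)\lesssim s^{1/20}$. We conclude by summing
over dyadic scales. Here we use that $\Phi_A$ is right-continuous, being an infimum of the
continuous increasing functions $\Phi_{A,D}$.
\end{proof}

\begin{proposition}\label{prop:linear}
There are positive numbers $(C_a)$ such that, for large $L$,
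\begin{itemize}
\item[(i)] $\Phi_{\{a\}}(s)=\Phi^\sq_{\{0\}}(s)+\log C_a+O(s^\gamma)$ for $|a|\le L$ and
$0<s\le L^{-1/2}$;
\item[(ii)] $\Phi_A(s)=\Phi^\sq_{A'}(s)+\sum_{a\in A}\log C_a+O(L^{-\gamma})$ for
$L$-spread $A$ and $0\le s\le L^{-1/(1+\eta)}$.
\end{itemize}
For bounded geometry and area weights, $C_a\asymp1$ and the estimates are uniform in the
choice of origin.
\end{proposition}

\begin{proof}
Let $\mathcal E$ be the sum of $\Phi_A-\Phi^\sq_{A'}$ and a constant. For $t\in[2,4]$, let
$\mathsf T\mathcal E(s)=\mathcal E(ts)$. The operator
$\mathsf P=\prod_{j=0}^{k-1}(\mathsf T-t^j)$ annihilates polynomials of degree less than
$k$. By Taylor's formula and Lemma~\ref{lem:local}(i), we have
$|\mathsf P\mathcal E(s)|\le Cs^\gamma$ whenever Proposition~\ref{prop:trace} applies with
$s_*=s$. We may assume $\gamma\le1/2$. Suppose that this is the case for all
$s\in[s_1,s_0]$, and that $|\mathcal E|\le Z$ on $[s_0,4^{k+1}s_0]$. Then
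\begin{equation}\label{eq:increment}
|\mathcal E(ts)-\mathcal E(s)|\le C\big(s^\gamma+Z(s/s_0)^{1/2}\big)
\qquad\text{for }s_1\le s\le s_0 .
\end{equation}
Indeed, if $\mathcal E_1=(\mathsf T-t^j)\mathcal E_2$ with $j\ge1$, then
$|\mathcal E_2(s)|\le t^{-1}(|\mathcal E_2(ts)|+|\mathcal E_1(s)|)$. The right side
of~\eqref{eq:increment} grows at most by the factor $t^{1/2}$ when $s$ is replaced by $ts$.
So, by induction downwards from $s_0$, a bound of this form passes from $\mathcal E_1$ to
$\mathcal E_2$. We use this for $j=k-1,\dots,1$.

For (i), take $A=\{a\}$, $z_0=a$, $s_0=L^{-1/20}$, and the constant equal to zero. Then
$s_1$ is arbitrary, and $Z=s_0^{-4}$ is admissible by Lemma~\ref{lem:local}(i). For
$s\le L^{-1/2}=s_0^{10}$, the right side of~\eqref{eq:increment} is at most
$C(s^\gamma+s^{1/20})$. Every number larger than $2$ is a product of numbers in $[2,4]$, so
$\mathcal E(s)$ converges as $s\to0$ at a polynomial rate. We call the limit $\log C_a$.

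For (ii), take $z_0=0$, $s_0=L^{-1/(1+\eta)}$, $s_1=L^{-20}$, and the constant equal to
$-\sum_a\log C_a$. By Lemma~\ref{lem:local}(ii) with $\rho=20L$, and by part (i), we may
take $Z=CL^{-\gamma}$. Summing~\eqref{eq:increment} over dyadic scales gives
$|\mathcal E|\le CL^{-\gamma}$ on $[s_1,s_0]$. Lemma~\ref{lem:far}, applied to both
patterns, extends this to $[0,s_1]$.

For bounded geometry all hypotheses are uniform in the origin. Taking the origin at $a$
and $L$ a large constant in the proof of (i), we get $|\log C_a|\le C$.
\end{proof}

We are ready to prove the theorems.

\begin{proof}[Proof of Theorems~\ref{thm:yang} and~\ref{thm:multi}]
Theorem~\ref{thm:multi}(i) is Proposition~\ref{prop:linear}(ii) at $s=0$, with the area
weights. The resulting $C_a$ are determined by the case $n=2$. To see this, take vertices
$b,b'$ near $L/2,iL/2$, write $C_a^2=(C_aC_b)(C_aC_{b'})/(C_bC_{b'})$, and let
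$L\to\infty$. In particular they do not depend on the weights $w$.

Suppose now that $(2J^*_e)$ has density $\m$. Take $w_e=2J^*_e/\m$ and $s=\m(\beta-1)$, so
that $e^{-2\beta J_e^*}=x_ee^{-sw_e}$. Put $s'=s(1+s^{1/2})$. We have $e^{sw_e}\ge1+sw_e$
everywhere, and $e^{sw_e}\le1+s'w_e$ in a window $D$ of radius $s^{-1-2\eta}$ around a
point of $A$. By the Griffiths inequalities and Lemma~\ref{lem:local}(i),
\begin{equation}\label{eq:sandwich}
\Phi_A(s)\le\log\la\sigma_A\ra^*_\beta\le\Phi_{A,D}(s')\le\Phi_A(s')+O(s).
\end{equation}
For $A=\{a\}$, this proves Theorem~\ref{thm:yang} in view of
Proposition~\ref{prop:linear}(i) and~\eqref{eq:onsager}.

For Theorem~\ref{thm:multi}(ii), note that~\eqref{eq:sandwich} also holds on $\Z^2$ at
$\beta'$, with the same $s$. By Proposition~\ref{prop:linear}(ii), it remains to show that
$\Phi^\sq_{A'}(s')-\Phi^\sq_{A'}(s)=O(s^\gamma)$. If $s'\le L^{-20}$, this follows from
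Lemma~\ref{lem:far}. Otherwise Proposition~\ref{prop:trace} applies with $s_*=s$, and gives
$s^k|\partial^k\Phi^\sq_{A',D'}|\le Cs^{-4\eta}$ on $[s,2s]$. By the Griffiths inequalities
and~\eqref{eq:onsager}, $|\Phi^\sq_{A',D'}|\le C\log(1/s)$ there. Interpolating between
these two bounds, we get $s|\partial\Phi^\sq_{A',D'}|\le Cs^{-4\eta}$. The required
difference is thus $O(s^{1/2-4\eta})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lis}]
We use the area weights, which satisfy $w_e\asymp1$. Both $\tanh\beta J_e$ for
$\beta\in[1/2,1]$ and $e^{-2\beta J^*_e}$ for $\beta\in[1,2]$ have the form
$x_e/(1+s_ew_e)$ with $s_e\asymp|\beta-1|$. By the Griffiths inequalities it is enough to
treat constant $s_e=s\le1$. Part (iii) then follows from Proposition~\ref{prop:linear}(i)
and~\eqref{eq:onsager}, and part (ii) follows from (i) by summation.

Let $\tau(u,v)$ be the two-point function of the free model on the subgraph $E_D$ of $\G$,
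with high-temperature weights~\eqref{eq:linear}. We let $D$ exhaust $V^*$ at the end. Take
vertices $a$ of $P_u$ and $b$ of $P_v$, and put $A=\{a,b\}$ and $L=|a-b|$. We may assume
that $L$ is large. By Proposition~\ref{prop:linear}, Lemma~\ref{lem:local}(ii)
and~\eqref{eq:square},
\begin{equation}\label{eq:dual}
e^{\Phi_A(s)}\asymp\max(s,1/L)^{1/4}.
\end{equation}
We regard the entries $R_A(e,e')$ as real $2\times2$ matrices, and use two known
inequalities:
\begin{equation}\label{eq:fermion}
\tau(u,v)\le Ce^{\Phi_{A,D}}\max_{e\ni u,\,e'\ni v}|R_A(e,e')|,\qquad
e^{\Phi_{A,D}}|R_A(e,e')|\le C\max_{u'\in e,\,v'\in e'}\tau(u',v').
\end{equation}
The first is obtained in the proof of~\cite[Lemma~4.1]{Lis}, before the ratio
$e^{\Phi_{A,D}}$ of the signed and unsigned partition functions is bounded by $1$. The
second holds for $e\ne e'$. It follows by taking absolute values in the expansion of the
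inverse Kac--Ward matrix, with signed weights, as a sum over subgraphs whose odd vertices
are an endpoint of $e$ and an endpoint of $e'$, divided by the signed partition
function~\cite{Lis14b,Cim}.

\emph{Upper bound.} We use the Combes--Thomas method~\cite{CT}. Let $\omega$ be
multiplication by $e^{\alpha s|z_e-v|}$, where $\alpha>0$ is small. Since $\Lambda_A$ acts
face by face, $\|\omega\Lambda_A\omega^{-1}-\Lambda_A\|\le C\alpha s$. Let $g_0$ be a unit
vector supported on the edges at $v$, and let $f=\omega R_Ag_0$. For $\alpha$ small enough
the mass term absorbs this perturbation, and so $W(f)\le\la\omega g_0,f\ra$. By
Lemma~\ref{lem:poincare}(iii) at $b$, the right side is at most $CW(f)^{1/2}$. Hence
$W(f)\le C$, and by the same lemma at $a$, we get $|f(e)|\le C$ for $e\ni u$. Thus
$|R_A(e,e')|\le Ce^{-\alpha sL}$. With~\eqref{eq:dual} and~\eqref{eq:fermion}, this gives
the upper bound in (i).

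\emph{Lower bound.} By monotonicity we may take $s=\delta/L$, where $\delta$ is a small
constant. Let $\lambda$ be a large constant, and let $L$ be large in terms of $\lambda$.
Fix a smooth $\chi$ equal to $1$ on $B(0,1)$ and supported in $B(0,2)$, and define
\[
\zeta(z)=\chi(s(z-a))\,\frac{(a-b)^{1/2}}{((z-a)(z-b))^{1/2}} .
\]
Then $c_a(\zeta)=\pm1$, $c_b(\zeta)=\pm i$, $\|\cD\zeta\|\le CsL^{1/2}$ and
$\|\zeta\|^2\le CL\log(1/\delta)$. Let $g_0(e)=\zeta(z_e)/\lambda$ if
$\lambda/4\le|z_e-b|\le\lambda/2$, and $g_0(e)=0$ otherwise, so that
$\|g_0\|\le C\lambda^{-1/2}$. Put $f=R_Ag_0$. Then $g=g_0-sMf$, up to a boundary term that
vanishes as $D$ grows.

Apply Proposition~\ref{prop:approx} with $h=2d$; the constants below do not depend on
$\lambda$ or $\delta$. Let $Z^2=W+s\|M^{1/2}f\|^2$. By the proposition
and~\eqref{eq:coercive},
\[
Z^2=\la g_0,f\ra\le C\lambda^{-1/2}\|f\|_{B(b,\lambda/2)}\le CY\le C(Z+1).
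\]
Hence $Y\le C$, and $\|f\|+\|\psi\|\le Cs^{-1/2}$. By Lemma~\ref{lem:dirac}(ii),
\[
2\pi|\Re c_a(\psi)|\ge\la G,\zeta\ra-|\la\psi,\cD\zeta\ra|-2\pi|\Im c_b(\psi)| .
\]
The contribution of $g_0$ to $\la G,\zeta\ra$ is at least some $c>0$, because
$|\zeta|^2\asymp1/\lambda$ on the annulus and $\zeta$ is almost constant on each square
there. The contribution of $sMf$ is at most $C(\delta\log(1/\delta))^{1/2}$ in absolute
value. The last two terms are at most $C\delta^{1/2}$ and $C\lambda^{-1/8}$. So
$|c_a(\psi)|\ge c/4\pi$ for small $\delta$ and large $\lambda$. The last estimate of
Proposition~\ref{prop:approx} gives
\[
\|F\|_{B(a,\lambda^{1/2})}\ge|c_a(\psi)|\lambda^{1/4}-C\ge1
\]
for large $\lambda$, which we now fix. It follows that $|R_A(e,e')|$ is bounded below for
some $e$ and $e'$ within distance $\lambda$ of $a$ and $b$ respectively.
By~\eqref{eq:dual} and~\eqref{eq:fermion}, $\tau(u',v')\ge c'L^{-1/4}$ for some $u'$ and
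$v'$ at bounded distance from $u$ and $v$. We finish with the Griffiths inequality
$\tau(u,v)\ge\tau(u,u')\tau(u',v')\tau(v',v)$.
\end{proof}

\section{Applications to random graphs}\label{sec:random}

In this section we verify our hypotheses for the Poisson--Delaunay triangulation. For a
triangulation, the two angles in~\eqref{eq:cc} are simply the angles opposite to $e^*$.

\begin{proposition}\label{prop:poisson}
Almost surely, the Delaunay triangulation of a Poisson process of unit intensity is a tame
circle pattern on which $(2J^*_e)$ has density $\pi/2$.
\end{proposition}

\begin{proof}
Let $R$ be large. Call a unit lattice square $q$ \emph{typical} if no disc of radius
$\log R$ centred within distance $5\log R$ of $q$ is empty, and within distance $10\log R$
of $q$ there are at most $\log^3R$ points, no two of them closer than $R^{-10}$. This fails
with probability at most $R^{-10}$. If $q$ is typical, then the triangles meeting it have
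circumradii at most $\log R$ and are determined by the points in this neighbourhood. Their
angles are at least $R^{-11}$, so $J^*_e\le C\log R$, and
\[
X_q:=\sum_{z_e\in q}2J^*_e|e^*|\le C\log^5R .
\]
By the Borel--Cantelli lemma, almost surely all squares in $B(0,R)$ are typical for all
large dyadic $R$. Hence the pattern is tame and $J^*_e$ is subpolynomial.

The same bounds show that $X_q$ has a finite second moment. So
$X_q\mathbf 1_{\{q\text{ typical}\}}$ has mean $\m+O(R^{-4})$, where $\m=\mathbb EX_q$.
These bounded variables split into $O(\log^2R)$ classes of independent ones. By Hoeffding's
inequality, their sum over a square of side $h\le R$ deviates from its mean by more than
$h\log^{10}R$ with probability at most $e^{-c\log^2R}$. A union bound and the
Borel--Cantelli lemma give~\eqref{eq:density} with $\kappa=1$.

It remains to compute $\m$. By the results of Miles~\cite{Miles}, the triangles have
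intensity $2$. The circumradius $r$ of the typical triangle has mean $3/4$ and is
independent of the angles, each of which has density
$\frac4{3\pi}((\pi-\theta)\cos\theta+\sin\theta)\sin\theta$ on $(0,\pi)$. Each angle
contributes $r\sin\theta\log\cot\frac\theta2$ to the sum of $2J^*_e|e^*|$. Using the
symmetry $\theta\mapsto\pi-\theta$ and then integrating by parts, we get
\begin{align*}
\m&=\frac6\pi\int_0^\pi\big((\pi-\theta)\cos\theta+\sin\theta\big)\sin^2\theta\,
\log\cot\tfrac\theta2\,d\theta\\
&=3\int_0^\pi\cos\theta\sin^2\theta\,\log\cot\tfrac\theta2\,d\theta
=\int_0^\pi\sin^2\theta\,d\theta=\frac\pi2 .\qedhere
\end{align*}
\end{proof}

\appendix
\section{}\label{app}

The statements of Lemma~\ref{lem:dirac} belong to the standard theory of Dirac operators
with branch points (compare~\cite{Palmer}). We prove them in the form used above.

\begin{proof}[Proof of Lemma~\ref{lem:dirac}]
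Away from $A$, the spinor $\psi$ is in $H^1$ by ellipticity. To study a point of $A$, move
it to the origin, multiply $\psi$ by a cutoff, and expand
\[
\psi=\sum_m\psi_m(r)e^{im\vartheta},\qquad
2\bar\partial\psi=\sum_mg_m(r)e^{i(m+1)\vartheta},\qquad m\in\Z+\tfrac12 .
\]
Then $(r^{-m}\psi_m)'=r^{-m}g_m$. Integrate from $\infty$ if $m>0$, and from $0$ if $m<0$.
In the second case a term $c_mr^m$ appears, and square integrability forces $c_m=0$ unless
$m=-1/2$. Once this term is removed, Young's inequality in the variable $\log r$ gives
$\|m\psi_m/r\|\le\|g_m\|$ in $L^2(r\,dr)$. So $\psi-c_{-1/2}z^{-1/2}$ is in $H^1$ near the
origin.

Let $\chi_a$ be a cutoff equal to $1$ on $B(a,\lambda)$ and supported in $B(a,2\lambda)$,
with $|\nabla\chi_a|\le2/\lambda$. Put $\psi_0=\psi-\sum_ac_a\chi_a(z-a)^{-1/2}$. This is an
$H^1$ spinor, and by~\eqref{eq:hardy} it is an $H^1$ limit of smooth spinors with compact
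support in $\C\setminus A$. Hence
\[
\|\nabla\psi_0\|=\|\cD\psi_0\|\le\|\cD\psi\|+C\lambda^{-1/2}\textstyle\sum_a|c_a|,
\]
and~\eqref{eq:hardy} gives (i). By the same approximation, $\psi_0$ does not contribute to
the left side of (ii). For $\psi=\psi'=c\chi_a(z-a)^{-1/2}$ we have
\[
\la\cD\psi,\psi\ra=-\Re\int\frac{c^2\,\bar\partial(\chi_a^2)}{z-a}=\pi\Re(c^2),
\]
and (ii) follows by polarization.

By (ii), the $c_a$ are continuous in the graph norm, so $\cD_A$ is closed, and
$\la\cD_A\psi,\psi\ra\ge0$. Therefore $\|(\cD_A+s)\psi\|\ge s\|\psi\|$ and the range of
$\cD_A+s$ is closed. If $\psi'$ is orthogonal to the range, then $\cD\psi'=s\psi'$, and by
(ii) all $c_a(\psi')$ are imaginary. So $s\|\psi'\|^2=\pi\sum_a\Re(c_a(\psi')^2)\le0$ and
$\psi'=0$. This shows that $\mathcal R_A$ is a well defined contraction.

To bound its singular values, rescale so that $s=1$. Let $\psi=\mathcal R_A\xi$ with
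$\|\xi\|=1$. For $\xi$ in a subspace of codimension at most $|A|$, all $c_a(\psi)$ vanish.
Then $\|\nabla\psi\|^2+\|\psi\|^2=1$, and so $\|\psi\|_{L^4}\le C$. Cover $\Omega$ by
$O(\rho^2/\delta^2)$ grid squares of side $\delta\le1$, and require in addition that $\psi$
have mean zero on each square that avoids $A$. Use the Poincar\'e inequality on these
squares, and the $L^4$ bound on the at most $4|A|$ others. This gives
$\|\psi\|_\Omega\le C\delta^{1/2}$ on a subspace of codimension $O(\rho^2/\delta^2)$. Thus
the $j$-th singular value of $\mathbf 1_\Omega\mathcal R_A$ is at most
$\min\{1,C(\rho^2/j)^{1/4}\}$, and (iii) follows.
\end{proof}

\end{document}
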